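\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}'}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\sS}{{\mathsf S}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\LG}{\check G}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\oGr}{\overline{\operatorname{Gr}}}
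\newcommand{\Op}{\operatorname{Op}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\vol}{\operatorname{vol}}

\title[Analytic Langlands correspondence in all types]
{The analytic Langlands correspondence over complex curves for simple groups of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected simple complex algebraic group, and let $X$ be a smooth projective complex curve of genus at least two. Etingof, Frenkel and Kazhdan conjectured that the square-integrable half-densities on the moduli space of $G$-bundles on $X$ decompose, under the Hecke operators and the quantum Hitchin Hamiltonians, into finite-dimensional eigenspaces indexed by the opers with real monodromy for the dual group. We prove this for every $G$, together with a formula for the Hecke eigenvalues. The passage from distributions on the moduli stack to the Hilbert space rests on an integrability statement, which we transfer to $\C$ from local fields of large positive characteristic.

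\section*{R\'esum\'e}
Nous d\'emontrons la correspondance de Langlands analytique d'Etingof, Frenkel et Kazhdan pour tout groupe simple et toute courbe complexe de genre au moins deux. L'\'enonc\'e d'int\'egrabilit\'e n\'ecessaire s'obtient par transfert depuis les corps locaux de grande caract\'eristique positive.
\end{abstract}

\maketitle

\section{Introduction}

We establish the analytic Langlands correspondence of P.~Etingof, E.~Frenkel and D.~Kazhdan \cite{EFK1}, \cite{EFK2} for simple groups of every type, over complex curves of genus at least two without parabolic points. The correspondence predicts that the Hecke operators and the global differential operators on the moduli space of $G$-bundles have a common $L^2$-eigenbasis, indexed by opers with real monodromy. The algebraic theory of Beilinson and Drinfeld \cite{BD} concerns $D$-modules on the whole moduli stack, while the Hilbert space only sees a dense open subset. To connect the two, one needs to know that compactly supported half-densities on the stack are square-integrable. Since the stack is not separated, this amounts to the convergence of an improper integral.

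Here we use the idea of R.~Cluckers, J.~Gordon and I.~Halupczok \cite{CGH1}, \cite{CGH2}: the convergence of an integral defined independently of the field may be checked over whichever local field is convenient. They used it to carry Harish-Chandra's integrability theorems into positive characteristic. We go the other way, from $\mathbb F_q((t))$ to $\C$. Over $\mathbb F_q((t))$ our integral counts integral models of a bundle, and deformation theory bounds their number. The transfer principle we need involves no additive characters and follows from resolution of singularities, much as in the work of Aizenbud and Avni \cite{AA}.

There are two main technical results. Theorem \ref{thm:reg} says that an eigendistribution of a self-adjoint Hecke operator on the stack is square-integrable if its eigenvalue is not zero. Theorem \ref{thm:kernel} says that the Hecke operators have no common kernel, even on distributions. For $\mathrm{PGL}_n$, the basic Hecke operator satisfies a scalar differential equation on the curve, which is the oper itself \cite{EFK2}. A general oper is not given by such an equation. We replace it by realizing each Hecke operator as one entry of a matrix of operators, and showing that these matrices multiply like representations of the dual group. This extends the $D$-module argument of \cite{EFK2}, and agrees with the gauge-theoretic picture of Gaiotto and Witten \cite{GW}.

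The subject goes back to a question of Langlands and to Teschner's conjecture for $\mathrm{SL}_2$ \cite{Te}; the Hecke operators originate in \cite{BK1} and in work of Kontsevich. For $\mathrm{PGL}_2$ with parabolic points, most of the conjectures were proved in genus zero in \cite{EFK3}, and compactness was proved in genus one by Klyuev \cite{Kl}. The square-integrability statement was conjectured by Braverman and Kazhdan \cite[Conjecture 3.5]{BK2}. Convergence on the very stable locus is known in rank two \cite{BKP}, and square-integrability is known for $\mathrm{PGL}_2$ in genus zero over non-Archimedean fields \cite{KP}. Our treatment of very unstable bundles is a quantitative form of the boundedness argument of \cite{BK2}, \cite{BKP}, which was inspired by \cite{DG}.

\section{Results}

\subsection{Notation}\label{sub:notation}
Let $X$ be a smooth connected projective curve over $\C$ of genus $g\ge2$. Let $G$ be a connected simple group, of any isogeny type, with Lie algebra $\fg$ and dual group $\LG$. A dominant coweight $\lambda$ of $G$ determines an irreducible representation $V_\lambda$ of $\LG$, whose dual is $V_{\lambda^*}$. For a line bundle $L$ and a section $a$ we put $|L|=L\otimes\bar L$ and $|a|=a\otimes\bar a$.

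Let $\cB$ be the stack of $G$-bundles on $X$. Its components are indexed by $\pi_1(G)$. Let $\omega$ be its canonical bundle, and let $\omega^{1/2}$ be the square root attached in \cite{BD} to a fixed theta characteristic. The stable bundles whose only automorphisms are central form a dense open substack, with smooth coarse moduli space $B^\circ$. We denote by $\cH$ the Hilbert space of square-integrable sections of $|\omega^{1/2}|$ on $B^\circ$.

For $x\in X$, let $Z_\lambda$ be the stack of pairs $(P,P')$ identified away from $x$ and in relative position $\lambda$ at $x$, with projections $q,q'$ to $\cB$. A local coordinate at $x$, which we fix without further mention, determines a trivialization $a_\lambda$ of $\omega_{Z_\lambda}\otimes q^*\omega^{-1/2}\otimes q'^*\omega^{-1/2}$, see \cite[Theorem 1.1]{EFK2}. The Hecke operator is
$$(H_\lambda(x)e)(P)=\int_{q^{-1}(P)}|a_\lambda|\,e(P').$$
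The following are identities between positive integral kernels, see \cite{BK1} and \cite[\S1.2]{EFK2}:
\begin{equation}\label{eq:formal}
H_\lambda(x)^t=H_{\lambda^*}(x),\quad H_\lambda(x)H_\mu(x)=H_{\lambda+\mu}(x),\quad [H_\lambda(x),H_\mu(y)]=0.
\end{equation}

A \emph{chart} is a smooth morphism $\pi:Y\to\cB$ from a variety, which need not be connected. A \emph{test section} on $Y$ is a smooth compactly supported section of $|\omega_Y\otimes\pi^*\omega^{-1/2}|$. We write $p_!$ for integration along the fibres of a smooth map $p$. A \emph{distribution} $\psi$ on $\cB$ is a family of continuous functionals on the test sections of all charts, such that $\psi(p_!f)=\psi(f)$ for every smooth morphism of charts $p$. The space of distributions is denoted by $\cD$.

Let $\Op$ be the affine space of $\LG$-opers determined by the theta characteristic, and let $A=\mathcal O(\Op)$. The algebra $A$ acts on $\omega^{1/2}$ by differential operators (see Appendix A), so $A$ and its complex conjugate act on $\cD$. For $\chi,\chi'\in\Op$, put
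$$\cD(\chi,\chi')=\{\psi\in\cD\mid D\psi=D(\chi)\psi,\ \bar D\psi=\overline{D(\chi')}\psi\text{ for all }D\in A\}.$$
An oper is \emph{real} if its monodromy $\rho:\pi_1(X,x_0)\to\LG$ is conjugate to $\bar\rho$, the bar referring to the split real form. Let $\tau$ be the Chevalley involution, chosen so that $\gamma\mapsto\tau(\bar\gamma)$ defines the compact form of $\LG$. It induces an involution $\chi\mapsto\chi^*$ of $\Op$.

\subsection{The statements}

\begin{thm}\label{thm:main}
There is an orthogonal Hilbert space decomposition
$$\cH=\bigoplus_{\chi\in\Op,\ \chi\text{ real}}E_\chi ,$$
in which $D\in A$ acts on $E_\chi$ by $D(\chi)$, and $\bar D$ acts by $\overline{D(\chi^*)}$, in the sense of distributions. For every real oper $\chi$, the space $E_\chi$ is a sum of lines, one supported on each component of $B^\circ$.
\end{thm}

To describe the Hecke eigenvalues, choose frames of $\chi$ and $\chi^*$ at $x_0$ in which the monodromies are $\rho$ and $\tau\circ\rho$. Parallel transport turns the highest weight sections of these opers (\S\ref{sub:opers}) into multivalued holomorphic functions $s_{\lambda,\chi}$ and $s_{\lambda,\chi^*}$ with values in $V_\lambda$.

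\begin{thm}\label{thm:hecke}
The operators $H_\lambda(x)$, $\lambda\ne0$, extend to commuting compact normal operators on $\cH$, with no common kernel and with simple joint spectrum. There are nondegenerate sesquilinear forms $u_\lambda$ on $V_\lambda$, invariant under the compact form of $\LG$, with the following property. For every real $\chi$ there is $\gamma\in\LG$ with $\gamma\bar\rho\gamma^{-1}=\rho$, and a basis $(e_z)$ of $E_\chi$ indexed by the centre of $\LG$, such that
\begin{equation}\label{eq:eigenvalue}
H_\lambda(x)e_z=u_\lambda\big((z\gamma)^{-1}s_{\lambda,\chi}(x),\,s_{\lambda,\chi^*}(x)\big)\,e_z .
\end{equation}
\end{thm}

These theorems contain Conjectures 1.2, 1.7 and 1.11(2) of \cite{EFK2} for complex curves without parabolic points. We deduce them from a statement in which no growth condition is assumed. It uses the embedding $\iota:\cH\to\cD$ constructed in \S\ref{sec:L2}.

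\begin{thm}\label{thm:distr}
The space $\cD(\chi,\chi')$ is nonzero if and only if $\chi$ is real and $\chi'=\chi^*$. In that case it has dimension $|\pi_1(G)|$ and is contained in $\iota(\cH)$.
\end{thm}

\begin{rem}
We use the theorem of Beilinson and Drinfeld on Hecke eigenmodules, and the regularity and irreducibility of the eigensheaves. The geometric Langlands theorem \cite{GR} is used once, to produce a distribution from a real oper. All of these are stated in Appendix A.
\end{rem}

The three theorems are proved in \S\ref{sec:proofs}. Appendix B contains the transfer principle and the facts about distribution-valued pairings that we need.

\section{Square-integrability of test sections}\label{sec:L2}

\subsection{The variety of isomorphisms}
Let $\pi:Y\to\cB$ and $\pi':Y'\to\cB$ be connected affine charts. The variety $I=Y\times_\cB Y'$ is smooth, the map $p:I\to Y\times Y'$ is affine, and
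\begin{equation}\label{eq:form}
p^*\cM\simeq\omega_I,\qquad \cM=(\omega_Y\otimes\pi^*\omega^{-1/2})\boxtimes(\omega_{Y'}\otimes\pi'^*\omega^{-1/2}).
\end{equation}
Choose a smooth variety $\bar I\supset I$, projective over $Y\times Y'$, such that $\partial=\bar I\setminus I$ is a divisor with simple normal crossings.

\begin{thm}\label{thm:L2}
The isomorphism \eqref{eq:form} extends to a morphism $p^*\cM\to\omega_{\bar I}$.
\end{thm}

For a test section $f$, let $\pi_!f$ be the half-density obtained by integration along the fibres over $B^\circ$. For nonnegative $f,f'$ we have
\begin{equation}\label{eq:inner}
|Z(G)|\int_{B^\circ}\pi_!f\cdot\pi'_!f'=\int_Ip^*(f\boxtimes f'),
\end{equation}
and the theorem shows that this is finite. By a partition of unity, on any chart $\pi_!f$ converges absolutely almost everywhere, and $\|\pi_!f\|\le C\|f\|_{C^0}$ for $f$ supported in a fixed compact set. Let $\cS\subset\cH$ be the space of all $\pi_!f$. It contains $C_c^\infty(B^\circ,|\omega^{1/2}|)$, so the formula $\iota(e)(f)=\int e\cdot\pi_!f$ defines an injection $\iota:\cH\to\cD$.

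\subsection{Integral models}\label{sub:models}
We use the notation $\Gr_\mu$, $W_\mu$, $\cL$ of \S\ref{sub:schubert}. The two universal bundles on $X\times\bar I$ are identified away from $\partial$. Hence, for some $n$,
\begin{equation}\label{eq:poles}
\ad P(-n\partial)\subset\ad P'\subset\ad P(n\partial).
\end{equation}
Let $\Sigma$ be the finite set of nonzero dominant $\mu$ such that $\langle\alpha,\mu\rangle\le n$ for all roots $\alpha$. Choose $m$ such that $G[[t]]$ acts on each $W_\mu$, $\mu\in\Sigma$, through its reduction modulo $t^m$.

All these data and their stated properties are defined over a finitely generated subring of $\C$. Until the end of \S\ref{sub:proofL2} we reduce them modulo a maximal ideal of a sufficiently large such subring, and keep the same notation. Let $k$ run over the finite extensions of the residue field, and put $q=|k|$, $O=k[[t]]$, $K=k((t))$. Constants will not depend on $k$.

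Let $P$ be the bundle on $X_O$ given by $y\in Y(O)$. A \emph{model} is a bundle $P'$ on $X_O$ identified with $P$ over $X_K$, taken up to isomorphism. Call it \emph{admissible} if $P'\ne P$, the special fibre of $P'$ lies in the image of $Y'$, and $t^n\ad P\subset\ad P'\subset t^{-n}\ad P$. The completion of $P$ along the special fibre is a $G[[t]]$-torsor on $X$. Let $W_{\mu,y}\to X$ be the associated bundle with fibre $W_\mu$. It depends only on $y$ modulo $t^m$, and equivariant bundles on $W_\mu$ give bundles on it.

\begin{lem}\label{lem:models}
There is a constant $c$ with the following property. To the admissible models one can assign, injectively, pairs $(\mu,\xi)$, where $\mu\in\Sigma$ and $\xi$ is a section of $W_{\mu,y}$ lying generically in $\Gr_\mu$, with $\deg\xi^*\cL\ge-c$. If $\sigma,\sigma'$ generate the $O$-modules $\omega_P,\omega_{P'}$, then
$$|\sigma'/\sigma|_K^{1/2}\le q^{\deg\xi^*\omega_{W_\mu}}.$$
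\end{lem}

\begin{proof}
Completing $P'$ along the special fibre gives a section of the associated bundle of affine Grassmannians over $X$. It determines $P'$, since regularity along the special fibre of an isomorphism over $X_K$ can be checked on the completion. Generically the section lies in one orbit $\Gr_\mu$, so it lies everywhere in $\oGr_\mu$. Admissibility gives $\mu\in\Sigma$. By properness, the section lifts uniquely to a section $\xi$ of $W_{\mu,y}$.

The sheaves $Q=\ad P/t^n\ad P$ and $Q'=\ad P'/t^n\ad P$ are vector bundles on $X$ of rank $n\dim G$. We have $\deg Q=0$ and $\deg Q'=\deg\xi^*\cL$. The bundle $Q'$ is a quotient of $\ad P'/t^{2n}\ad P'$, an iterated extension of copies of $\ad P'_k$. The slopes of $\ad P'_k$ are bounded, because $Y'$ is of finite type. Hence $\deg Q'\ge-c$.

Finally, $\omega_P=\det R\Gamma(X_O,\ad P)$. A generator of $\det R\Gamma(X_O,t^n\ad P)$ equals both $t^{\chi(Q)}\sigma$ and $t^{\chi(Q')}\sigma'$ up to units, where $\chi$ denotes the Euler characteristic. So $|\sigma'/\sigma|_K=q^{\deg\xi^*\cL}$. By \eqref{eq:canonical}, $\deg\xi^*\cL\le2\deg\xi^*\omega_{W_\mu}$.
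\end{proof}

Let $J$ be the jet scheme with $J(k)=Y(O/t^m)$. Let $J_\mu$ be the scheme of pairs $(y,\xi)$, where $y\in J$ and $\xi$ is a section of $W_{\mu,y}$ lying generically in $\Gr_\mu$, with $\deg\xi^*\cL\ge-c$.

\begin{lem}\label{lem:dim}
The scheme $J_\mu$ is of finite type, and its dimension at $(y,\xi)$ is at most
$$\dim J-\deg\xi^*\omega_{W_\mu}-(g-1)\dim\Gr_\mu .$$
\end{lem}

\begin{proof}
The ample bundle $\cL^{-a}(-E)$ of \S\ref{sub:schubert} has degree at most $ac$ on $\xi$. This gives the first assertion.

Put $T=\xi^*T_{W_\mu}$. Deformation theory of sections gives an exact sequence
$$0\to H^0(X,T)\to T_{(y,\xi)}J_\mu\to T_yJ\to H^1(X,T).$$
The last arrow is the composite
$$T_yJ\to H^1(X,\ad P/t^m)\to H^1(X,T).$$
The first of these maps is onto because $Y\to\cB$ is smooth. The second comes from the infinitesimal action $\ad P/t^m\to T$. This has torsion cokernel, since $\xi$ lies generically in the open orbit, so the second map is onto as well. Thus $\dim T_{(y,\xi)}J_\mu=\dim J+\chi(T)$, and we apply Riemann--Roch.
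\end{proof}

\subsection{Proof of Theorem \ref{thm:L2}}\label{sub:proofL2}
Let $\cT_k\subset\bar I(O)$ be the set of arcs meeting $\partial$ with multiplicity one. By the transfer principle, Theorem \ref{thm:transfer}, it suffices to show that $\vol(\cT_k)\to0$ as $q\to\infty$.

A point of $\cT_k$ consists of $y\in Y(O)$, $y'\in Y'(O)$ and an isomorphism of the corresponding bundles over $X_K$. It therefore defines a model $P'$ of $P$. The isomorphism does not extend over $X_O$, since the arc does not lie in $I(O)$. Together with \eqref{eq:poles}, this shows that $P'$ is admissible.

Fix $y$ and $P'$. The remaining data are $O$-points of the smooth $O$-scheme $Y'\times_\cB\{P'\}$. The canonical volume of this set is at most a constant, by the Lang--Weil bound for the fibres of $Y'\times_\cB Y'\to Y'$. By \eqref{eq:form}, our measure is the product of this canonical measure, the canonical measure on $Y(O)$, and $|\sigma'/\sigma|_K^{1/2}$. Each fibre of $Y(O)\to J(k)$ has volume $q^{-\dim J}$. So Lemma \ref{lem:models} gives
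$$\vol(\cT_k)\le C\sum_{\mu\in\Sigma}\ \sum_{(y,\xi)\in J_\mu(k)}q^{\deg\xi^*\omega_{W_\mu}-\dim J}.$$
The exponent is constant on each connected component of $J_\mu$. By Lemma \ref{lem:dim} and Lang--Weil, the sum is at most $C'\sum_{\mu\in\Sigma}q^{-(g-1)\dim\Gr_\mu}$. This tends to zero, because $g\ge2$ and $0\notin\Sigma$. \qed

\begin{cor}\label{cor:parts}
For $D\in A$ with transpose $D^t$, and test sections $f,f'$,
$$\big(D\,\iota(\pi'_!f')\big)(f)=\big(D^t\iota(\pi_!f)\big)(f').$$
\end{cor}

\begin{proof}
We may assume the charts connected and affine. Lift $D$ and $D^t$ to holomorphic differential operators $D_1$ on $Y$ and $D_2$ on $Y'$. We must show that $D_1-D_2$ kills the distribution on $Y\times Y'$ given by the right side of \eqref{eq:inner}. Over $B^\circ\times B^\circ$ this distribution is a multiple of the pullback of the kernel of the identity operator, so there the assertion is the definition of $D^t$. Every component of $I$ meets the preimage of $B^\circ\times B^\circ$. By Theorem \ref{thm:L2}, Lemma \ref{lem:pv} applies to $\bar I\to Y\times Y'$ and gives the assertion everywhere.
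\end{proof}

\section{Eigendistributions of Hecke operators}

\subsection{The action on distributions}\label{sub:action}
Replace the fibres of $q':Z_\lambda\to\cB$ by the resolutions of their closures from \S\ref{sub:schubert}. We obtain a stack $\tilde Z_\lambda$ on which $q'$ is smooth, $q$ is proper, and $a_\lambda$ is regular, by \eqref{eq:canonical}. Given a test section $f$ on $Y$, regard $Y_1=Y\times_{\cB,q}\tilde Z_\lambda$ as a chart by means of $q'$. Then $f_1=|a_\lambda|f$ is a test section on $Y_1$, and we define
$$(H_\lambda(x)\psi)(f)=\psi(f_1),\qquad\psi\in\cD.$$
By Fubini's theorem, the image of $f_1$ in $\cS$ is $H_{\lambda^*}(x)\pi_!f$, with absolute convergence almost everywhere. So the Hecke operators preserve $\cS$, satisfy \eqref{eq:formal} there, and commute with $\iota$.

\subsection{Reduction to a compact set}

\begin{lem}\label{lem:contract}
There is a quasi-compact open substack $U\subset\cB$ such that every $P\notin U$ admits an affine chart $Y$ with the following properties.
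\begin{enumerate}
\item $\dim Y=h^1(X,\ad P)$.
\item $\Gm$ acts on $Y$ over $\cB$ and fixes a point above $P$. The action extends to the multiplicative monoid $\mathbb A^1$.
\item There is a nowhere vanishing section $\eta$ of $\omega_Y\otimes\pi^*\omega^{-1/2}$ and $b>0$ such that $t^*\eta=t^b\eta$ for $t\in\Gm$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the Harder--Narasimhan reduction, as recalled for instance in \cite{DG}. The bundles whose type $\nu$ satisfies $\langle\alpha,\nu\rangle\le2g-2$ for all simple roots $\alpha$ form a bounded family. Let $U$ contain them.

If $P\notin U$, choose a simple root $\alpha$ with $\langle\alpha,\nu\rangle>2g-2$. Extend the Harder--Narasimhan reduction to the maximal parabolic subgroup defined by $\alpha$. The bundles associated with the graded pieces of its nilradical have all slopes greater than $2g-2$, hence have no $H^1$. Therefore $P$ reduces to the Levi subgroup, whose centre gives a homomorphism $\Gm\to\operatorname{Aut}(P)$. With a suitable choice of sign, the weight decomposition $\ad P=\bigoplus_j\fa_j$ satisfies
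$$H^0(X,\fa_j)=H^1(X,\fa_{-j})=0\qquad(j>0).$$

Write a neighbourhood of $P$ as $[R/\mathrm{GL}_N]$ with $R$ smooth and quasi-projective. Our $\Gm$ fixes a point $y\in R$ above $P$. In an invariant affine neighbourhood of $y$, cut out by homogeneous functions a slice $Y$ transversal to the orbit of $y$. After shrinking, $Y$ is a connected invariant affine chart, $T_yY=H^1(X,\ad P)$, and there is a homogeneous trivialization $\eta$. The weights on $T_yY$ are nonnegative. Since $\mathcal O(Y)$ embeds in the completed local ring at $y$, it is nonnegatively graded, so the action extends to $\mathbb A^1$.

The degree of $\eta$ can be computed at $y$. Put $h_j^i=h^i(X,\fa_j)$. Since $\omega_P=\det R\Gamma(X,\ad P)$,
$$b=\sum_{j>0}jh^1_j-\frac12\sum_{j>0}j(h^1_j+h^0_{-j})=\frac12\sum_{j>0}j(h^1_j-h^0_{-j}).$$
The bundles $\fa_j$ and $\fa_{-j}$ are dual, so Riemann--Roch gives $h^1_j-h^0_{-j}=(2g-2)\operatorname{rk}\fa_j$. Hence $b>0$.
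\end{proof}

By uniformization \cite{DS}, $U$ lies in the image of a projective subvariety of the affine Grassmannian. A map to $\cB$ lifts to a chart locally in the analytic topology. Hence we can fix a chart $Y_0$ and a relatively compact open subset $\Omega\subset Y_0$ whose image contains $U(\C)$.

Call an operator from test sections on $Y$ to test sections on $Y'$ \emph{elementary} if it has the form $f\mapsto\pr'_!(\kappa\cdot\pr^*f)$, where $\kappa$ is a smooth compactly supported density along the fibres of $\pr:Y\times_\cB Y'\to Y$. Such operators are bounded in every $C^r$-norm. Their class is closed under sums and composition, and under composition with multiplication by smooth functions and with automorphisms of charts.

\begin{prop}\label{prop:fold}
Let $C$ be a compact subset of a chart. There is a linear map $R$, from test sections supported in $C$ to test sections supported in $\Omega$, such that:
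\begin{enumerate}
\item $\psi(Rf)=\psi(f)$ for all $\psi\in\cD$;
\item $R$ is the limit, in every $C^r$ operator norm, of a sequence of elementary operators with kernels supported over $\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $y\in Y$ and $y'\in Y'$ lie over the same bundle. We can choose $\kappa$ supported near a point above $(y,y')$, with fibre integral $1$ near $y$. The resulting elementary operator moves test sections supported near $y$ to test sections supported near $y'$, and preserves the value of every $\psi$. By a partition of unity it is therefore enough to treat, for each bundle $P$, a neighbourhood of one point above $P$ in one chart. The same remark settles the case $P\in U$.

We argue by induction on $h^1(X,\ad P)$. Let $P\notin U$, let $Y$ be given by Lemma \ref{lem:contract}, and let $Y^0$ be the fixed locus. At $y\notin Y^0$ the surjection $T_yY\to H^1(X,\ad\pi(y))$ kills the nonzero tangent vector to the $\Gm$-orbit. So $h^1(X,\ad\pi(y))<h^1(X,\ad P)$, and the proposition holds for compact subsets of $Y\setminus Y^0$.

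Now let $C\subset Y$ be any compact set. Embed $Y$ as a closed subvariety of affine space by homogeneous coordinates. Let $\theta$ be a smooth compactly supported function of the coordinates of positive degree, equal to $1$ on $C$ and near $Y^0$. Let $a$ denote the action of $1/2\in\Gm$, and put $\theta_j=\theta\circ a^{-j}$. For $f=\varphi|\eta|$ supported in $C$, write
$$f=\theta_nf+\sum_{0\le j<n}(\theta_j-\theta_{j+1})f.$$
Every $\psi\in\cD$ is invariant under $a$, so
$$\psi(f)=4^{-nb}\psi\big(\theta\cdot(\varphi\circ a^n)|\eta|\big)+\sum_{0\le j<n}4^{-jb}\psi\big((\theta-\theta_1)(\varphi\circ a^j)|\eta|\big).$$
The test sections on the right have supports in a fixed compact set. Their $C^r$-norms are at most $C_r\|f\|_{C^r}$, because the action extends to $\mathbb A^1$. Letting $n\to\infty$, we obtain $\psi(f)=\psi(R'f)$, where
$$R'f=\sum_{j\ge0}4^{-jb}(\theta-\theta_1)(\varphi\circ a^j)|\eta|.$$
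This series converges in every $C^r$ operator norm, and its terms are supported in a fixed compact subset of $Y\setminus Y^0$. Composing $R'$ with the operator already constructed for that subset gives $R$.
\end{proof}

\subsection{Chains of modifications}
Fix $x\in X$ and $\lambda=\lambda^*\ne0$. A \emph{chain} is a sequence $P_0,\dots,P_N$ of bundles identified away from $x$, in which consecutive terms are in relative position $\lambda$. The chains with a given $P_0$ form a smooth irreducible variety.

\begin{lem}\label{lem:chain}
There is $N$ such that, for every $P_0$ in the image of $Y_0$, the map from this variety to $\cB$ given by $P_N$ is smooth on a dense open subset.
\end{lem}

\begin{proof}
The tangent space to the variety of chains is spanned by the deformations in which a formal section of $\ad P_i$ at $x$ moves $P_{i+1},\dots,P_N$. So the image of the differential is the image of the connecting map
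$$H^0\Big(X,\sum_i\ad P_i\big/\ad P_N\Big)\to H^1(X,\ad P_N).$$
By Serre duality and the Killing form, the cokernel is dual to
$$\Theta=\bigcap_iH^0(X,\omega_X\otimes\ad P_i).$$

Let $0\ne\phi\in\Theta$, and let $v\in\fg$ be its leading coefficient at $x$ in a trivialization of $P_N$. Since $\fg$ is simple, the conjugates of $v$ span $\fg$. One of them therefore has a nonzero component along a root $\alpha$ with $\langle\alpha,\lambda\rangle>0$. Hence we can choose $P_{N+1}$ so that the order of $\phi$ at $x$ decreases. After finitely many steps $\phi$ has a pole, and $\dim\Theta$ has dropped. Thus every $P_0$ begins a chain with $\Theta=0$.

The bundles $P_0$ that begin such a chain of length $N$ form an open substack, which increases with $N$. Quasi-compactness of $Y_0$ finishes the proof.
\end{proof}

\subsection{Regularity}
Let $B_r$ be the $C^r$-completion of the space of test sections supported in $\Omega$. Iterating the construction of \S\ref{sub:action} $j$ times turns such a section $f$ into a test section $f_j$, supported in a fixed compact subset of a chart $Y_j$. Put $T_jf=Rf_j$. The operator $T_j$ is bounded on every $B_r$. With $H=H_\lambda(x)$, Proposition \ref{prop:fold} gives
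\begin{equation}\label{eq:intertwine}
\psi(T_jf)=(H^j\psi)(f),\qquad\pi_!T_jf=H^j\pi_!f.
\end{equation}
The second identity follows by taking $\psi\in\iota(\cH)$. Put $T=T_N$, with $N$ as in Lemma \ref{lem:chain}.

\begin{lem}\label{lem:compact}
The operator $T$ is compact on every $B_r$. On $B_0$ it is a norm limit of operators with smooth compactly supported kernels.
\end{lem}

\begin{proof}
By Proposition \ref{prop:fold}(2), we may replace $R$ by an elementary operator. Then $Tf=p_!(\kappa\cdot p_0^*f)$, where $p,p_0:Y_N\times_\cB Y_0\to Y_0$ are the maps to the two ends, $p$ is smooth, and $\kappa$ is smooth with compact support. By Lemma \ref{lem:chain}, the Zariski open set on which $(p,p_0)$ is a submersion is dense in every fibre of $p$.

Let $\theta$ run through an increasing sequence of smooth cutoff functions, compactly supported in this open set and exhausting it. By Dini's theorem, the fibre integrals of $(1-\theta)$ times the absolute value of $\kappa$ tend to zero uniformly. The operator defined by $\theta\kappa$ has a smooth compactly supported kernel. Given $\varepsilon>0$, we can choose $\theta$ so that the remaining operator $T'$ satisfies
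$$\|T'f\|_{C^r}\le\varepsilon\|f\|_{C^r}+C_\varepsilon\|f\|_{C^{r-1}},$$
with no second term when $r=0$. Indeed, on differentiating under the integral, the terms with $r$ derivatives on $f$ have none on $\theta$.

This proves both assertions for $r=0$. For $r>0$, every bounded sequence in $B_r$ has a subsequence converging in $B_{r-1}$. The estimate, for all $\varepsilon$, shows that its image under $T$ is a Cauchy sequence in $B_r$.
\end{proof}

\begin{thm}\label{thm:reg}
For every $\lambda\ne0$, the operator $H_\lambda(x)$ extends from $\cS$ to a compact operator on $\cH$. If $\lambda=\lambda^*$ and $\psi\in\cD$ satisfies $H_\lambda(x)\psi=\beta\psi$ with $\beta\ne0$, then $\psi\in\iota(\cS)$.
\end{thm}

\begin{proof}
By \eqref{eq:formal}, $\|H_\lambda(x)e\|^2=\langle H_{\lambda+\lambda^*}(x)e,e\rangle$ for $e\in\cS$. So we may assume that $\lambda=\lambda^*$. For the first assertion we follow Lax \cite{Lax}. As $H$ is symmetric, the sequence $\|H^je\|$ is logarithmically convex, whence
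\begin{equation}\label{eq:lax}
\|He\|\le\|e\|\limsup_{j\to\infty}\|H^je\|^{1/j}.
\end{equation}
The map $\pi_!:B_0\to\cH$ is bounded, and every element of $\cS$ comes from a test section supported in $\Omega$. So \eqref{eq:intertwine} and \eqref{eq:lax} give $\|H\|\le\|T_1\|_{B_0}$.

Let $\delta>0$. Since $T$ is compact, $B_0$ has a closed $T$-stable subspace of finite codimension on which the spectral radius of $T$ is at most $\delta$. The closure of its image has finite codimension in $\cH$. There $H^N$ has norm at most $\delta$, by \eqref{eq:lax} applied to $H^N$. Hence $H^N$ is compact, and so is the self-adjoint operator $H$.

Now let $\Pi$ be the Riesz projector of $T$ at $\beta^N$. The resolvents on the spaces $B_r$ are compatible, so these projectors are compatible too. Since $B_r$ is dense in $B_0$ and $\Pi$ has finite rank, $\Pi B_0=\Pi B_r$ for all $r$. Thus $\Pi B_0$ consists of test sections on $Y_0$. If $\Pi'$ is the spectral projector of $H^N$ at $\beta^N$, then $\pi_!\Pi=\Pi'\pi_!$. Consequently $\Pi'\cH\subset\cS$.

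The distribution $\psi$ is continuous on some $B_r$, and satisfies $\psi\circ T=\beta^N\psi$. Hence $\psi=\psi\circ\Pi$, so $\psi$ extends continuously to $B_0$. By Lemma \ref{lem:compact}, the measure $\psi=\beta^{-N}\psi\circ T$ on $\Omega$ is a limit of smooth measures in total variation. It is therefore absolutely continuous. Over $B^\circ$ it is the pullback of a half-density $\psi^\circ$, and the rest of $\Omega$ has measure zero. Fubini's theorem gives $\psi(f)=\int\psi^\circ\cdot\pi_!f$ for $f\in B_0$. In particular, $\psi$ vanishes on the kernel of $\pi_!$. As $\Pi B_0$ is finite-dimensional,
$$|\psi(f)|=|\psi(\Pi f)|\le C\|\pi_!\Pi f\|\le C\|\pi_!f\|.$$
So there is $e\in\cH$ with $\psi=\iota(e)$ on $\Omega$, and hence on every chart by Proposition \ref{prop:fold}. Since $\iota$ is injective, $He=\beta e$. Therefore $e\in\Pi'\cH\subset\cS$.
\end{proof}

\section{Hecke operators as ``matrix coefficients''}

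\subsection{The operators $h_\lambda$}
Let $\cV_\lambda$ be the universal oper bundle on $\Op\times X$, with its connection $\nabla$ along $X$ and its highest weight section $s_\lambda$ (see \S\ref{sub:opers}). Its restriction $\cV_{\lambda,x}$ to $\Op\times\{x\}$ is an $A$-module.

\begin{prop}\label{prop:h}
There are operators $h_\lambda(v,w)$ on $\cD$, biadditive in $v,w\in\cV_{\lambda,x}$, with the following properties.
\begin{enumerate}
\item They commute with $A$ and $\bar A$, and $h_\lambda(Dv,D'w)=D\bar D'h_\lambda(v,w)$ for $D,D'\in A$.
\item For local sections $v,w$ of $\cV_\lambda$, they depend smoothly on $x$, and
$$\partial_xh_\lambda(v,w)=h_\lambda(\nabla v,w),\qquad\bar\partial_xh_\lambda(v,w)=h_\lambda(v,\nabla w).$$
\item $h_\lambda(s_\lambda(x),s_\lambda(x))=H_\lambda(x)$, and $h_0(1,1)$ is the identity.
\item Write $V_\lambda\otimes V_\mu=\bigoplus_\nu N_\nu\otimes V_\nu$. There are nondegenerate sesquilinear forms $b_\nu$ on the multiplicity spaces $N_\nu$ such that, on $\cV_{\lambda,x}\otimes_A\cV_{\mu,x}$,
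\begin{equation}\label{eq:product}
h_\lambda\otimes h_\mu=\bigoplus_\nu b_\nu\otimes h_\nu.
\end{equation}
Here the left side sends $(v\otimes v',w\otimes w')$ to $h_\lambda(v,w)h_\mu(v',w')$.
\item Operators attached to distinct points of $X$ commute.
\end{enumerate}
\end{prop}

\begin{proof}
We use the $D$-module $M$ and the Hecke functors $\sT_\lambda$ of \S\ref{sub:BD}, and the pairings of \S\ref{sub:pairings}. The module $M$ is induced from $\omega^{1/2}$. So a pairing on $M$ is determined by its value on the generators, and this value is an arbitrary $\psi\in\cD$. Denote that pairing by $\sS_\psi$.

Form the twisted external product of $\sS_\psi$ with the pairing $\sS_\lambda$ of Lemma \ref{lem:IC}, and take its direct image. The result is a pairing $\sT_{\lambda,x}\sS_\psi$ on $\sT_{\lambda,x}M$, which is $M\otimes_A\cV_{\lambda,x}$ by Theorem \ref{thm:BD}. The vectors $v,w$ define two morphisms $M\to M\otimes_A\cV_{\lambda,x}$. Pulling back along them gives a pairing on $M$, that is, a distribution. This is $h_\lambda(v,w)\psi$.

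Property (1) follows from the functoriality of the construction and the $A$-linearity in Theorem \ref{thm:BD}.

For (2), carry out the construction with $x$ variable. The twisted external product takes values in currents that depend smoothly on $x$. This property is preserved by differential operators and by proper direct image over $X$. So the resulting pairing on $\cB\times X$ is smooth in $x$, and restricts to the one above. Its linearity over the differential operators on $X$ and their conjugates is (2).

Consider the sections of $\sT_{\lambda,x}M$ defined by $a_\lambda$. By Lemma \ref{lem:IC} and property (P2) of \S\ref{sub:pairings}, the value of the pairing on them is the direct image of $|a_\lambda|q'^*\psi$ from $\tilde Z_\lambda$. This is $H_\lambda(x)\psi$. By Theorem \ref{thm:BD}(2), we obtain (3) after multiplying $\sS_\lambda$ by a nonzero constant.

By functoriality, the left side of \eqref{eq:product} applied to $\psi$ is the matrix of $\sT_{\lambda,x}\sT_{\mu,x}\sS_\psi$. This is a direct image from the stack of two successive modifications. We can compute it by first forgetting the middle bundle. In both computations the intermediate direct images lie in degree zero, by Theorem \ref{thm:BD} and by exactness of convolution. So, by (P2), our pairing is obtained from $\sS_\psi$ and the pairing $\sS_\lambda*\sS_\mu$ on
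$$\IC_\lambda*\IC_\mu=\bigoplus_\nu N_\nu\otimes\IC_\nu.$$
By (P3), $\sS_\lambda*\sS_\mu$ is nondegenerate. The modules $\IC_\nu$ are simple, pairwise non-isomorphic, and isomorphic to their Hermitian duals. Schur's lemma gives $\sS_\lambda*\sS_\mu=\bigoplus b_\nu\otimes\sS_\nu$ with $b_\nu$ nondegenerate. Since the isomorphisms of Theorem \ref{thm:BD} respect tensor products, (4) follows.

For distinct points, both orders of composition are direct images of the same pairing from the stack of simultaneous modifications. Possible signs occur in both arguments and cancel. This gives (5).
\end{proof}

\subsection{The common kernel}
Fix $x\in X$. Let $\cW_\lambda\subset\cV_{\lambda,x}$ be the $A$-submodule generated by the derivatives $(\nabla^js_\lambda)(x)$, $j\ge0$. In general it is a proper submodule. Recall that $V_{\lambda+\mu}$ occurs once in $V_\lambda\otimes V_\mu$, as the Cartan component. We write $v\cdot v'$ for the projection of $v\otimes v'$ onto it.

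\begin{lem}\label{lem:generate}
For all large $n$ we have $\cV_{(n-1)\lambda,x}\cdot\cW_\lambda=\cV_{n\lambda,x}$.
\end{lem}

\begin{proof}
The ring $\bigoplus_n\cV_{n\lambda,x}\simeq A\otimes\bigoplus_nV_{n\lambda}$ is generated over $A$ in degree one. It is the coordinate ring of the product of $\Op$ with the cone of highest weight vectors in $V_\lambda^*$. By the Nullstellensatz, it suffices to show that $\cW_\lambda$ does not vanish at a point $(\chi,\ell)$ with $\ell\ne0$. Extend $\ell$ to a horizontal section near $x$. We must show that $\ell(s_\lambda)$ is not identically zero.

We use an argument familiar from the theory of Miura opers \cite{Fr}. Let $\fb'$ be a horizontal Borel subalgebra stabilizing the line of $\ell$, and let $\fb$ be the Borel subalgebra given by the oper. On a nonempty open set their relative position is constant. There the derivative of $\fb$ in a flat frame lies in $(\fb'+\fb)/\fb$. This space is a sum of root spaces for a common Cartan subalgebra. By the oper condition, the derivative has a nonzero component along every negative simple root. Hence $\fb'$ is opposite to $\fb$, and $\ell(s_\lambda)\ne0$ on this set.
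\end{proof}

\begin{thm}\label{thm:kernel}
Let $\lambda$ be a dominant coweight and $\psi\in\cD$. If $H_\lambda(y)\psi=0$ for all $y$ in a nonempty analytic open subset of $X$, then $\psi=0$.
\end{thm}

\begin{proof}
Take $x$ in this subset. Differentiating, and using Proposition \ref{prop:h}(1)--(3), we get
$$h_\lambda(\cW_\lambda,\cW_\lambda)\psi=0.$$
We enlarge the two arguments one at a time.

Choose $n$ as in Lemma \ref{lem:generate}, and put $\mu=n\lambda$. The Cartan embedding $\cV_\mu\subset\cV_{\mu-\lambda}\otimes\cV_\lambda$ is horizontal and sends $s_\mu$ to a multiple of $s_{\mu-\lambda}\otimes s_\lambda$. So it sends $\cW_\mu$ into $\cV_{\mu-\lambda,x}\otimes_A\cW_\lambda$. Evaluate \eqref{eq:product} at $(v'\otimes v,w)$, where $v'\in\cV_{\mu-\lambda,x}$, $v\in\cW_\lambda$ and $w\in\cW_\mu$. The left side kills $\psi$. On the right only the Cartan component contributes, because $w$ lies in it. Thus $h_\mu(v'\cdot v,w)\psi=0$, and the lemma gives
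$$h_\mu(\cV_{\mu,x},\cW_\mu)\psi=0.$$

Next choose $n'$ as in the lemma for $\mu$, and put $\nu=n'\mu$. Evaluate \eqref{eq:product} for $V_{\nu-\mu}\otimes V_\mu$ at $(v,w'\otimes w)$, where $v$ lies in the Cartan component and $w\in\cW_\mu$. In the same way we find that $h_\nu(v,w'\cdot w)\psi=0$. Hence
$$h_\nu(\cV_{\nu,x},\cV_{\nu,x})\psi=0.$$

Finally, evaluate \eqref{eq:product} for $V_{\nu^*}\otimes V_\nu$ with a nonzero invariant vector in both arguments. The left side kills $\psi$, and the right side is a nonzero multiple of the identity.
\end{proof}

\section{The spectrum and real opers}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:distr}}\label{sub:proofdistr}
An element of $\cD(\chi,\chi')$ is a pairing between the modules $\Delta_\chi$ and $\Delta_{\chi'}$ of \S\ref{sub:eigensheaves}. By (P3),
\begin{equation}\label{eq:hom}
\cD(\chi,\chi')=\operatorname{Hom}(\Delta_\chi,\Delta_{\chi'}^h),
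\end{equation}
where $h$ denotes the Hermitian dual. By Theorem \ref{thm:sheaves}(1), this space has dimension at most one on each component of $\cB$.

\subsubsection{Square-integrability}
Suppose that $\cD(\chi,\chi')\ne0$. This space is stable under all the operators $h_\lambda(v,w)$. Fix $\lambda=\lambda^*\ne0$. The commuting operators $H_\lambda(x)$, $x\in X$, have a common eigenvector in it. One of its eigenvalues is nonzero by Theorem \ref{thm:kernel}, so it lies in $\iota(\cS)$ by Theorem \ref{thm:reg}. Thus the space $E=\iota^{-1}\cD(\chi,\chi')$ is nonzero. Let $e\in E$ be a common eigenvector of all Hecke operators, with eigenvalues $\beta_\lambda(x)$. The same two theorems show that $e\in\cS$, and that no $\beta_\lambda$ vanishes on a nonempty open set.

The centre of $\LG$ is the character group of $\pi_1(G)$, so a central element $z$ defines a locally constant function on $\cB$. Since $H_\lambda(x)$ shifts components by the class of $\lambda$, multiplying $e$ by this function or its inverse gives an eigenvector $e_z\in E$ with eigenvalues $\lambda(z)^{-1}\beta_\lambda(x)$. These $|\pi_1(G)|$ systems of eigenvalues are distinct. By \eqref{eq:hom}, the $\iota(e_z)$ form a basis of $\cD(\chi,\chi')$.

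Applying Corollary \ref{cor:parts} to $e$ and $\bar e$ gives $D(\chi)\|e\|^2=D^t(\chi')\|e\|^2$ for all $D\in A$. By \eqref{eq:transpose}, $\chi'=\chi^*$.

\subsubsection{Reality}\label{subsub:real}
An operator $h_\lambda(v,w)$ at $x$ commutes with $H_\mu(y)$ for $y\ne x$. These Hecke operators separate the $e_z$, so $\iota(e)$ is an eigenvector of $h_\lambda(v,w)$. Call the eigenvalue $h^e_\lambda(v,w)$. By Proposition \ref{prop:h}, $h^e_\lambda$ is a horizontal sesquilinear pairing between the flat bundles associated with $V_\lambda$ by $\chi$ and by $\chi^*$. In the chosen frames at $x_0$, we obtain a family of scalar-valued forms on the spaces $V_\lambda$ which satisfies \eqref{eq:product} and has $h^e_0(1,1)=1$. Call such a family \emph{multiplicative}. The forms $b_\nu$ in this definition do not depend on $\chi$ or $e$.

Every multiplicative family $(u_\lambda)$ is nondegenerate. Indeed, given $v\ne0$, choose $v'\in V_{\lambda^*}$ such that $v\otimes v'$ has a nonzero invariant component. By \eqref{eq:product}, it pairs nontrivially with the invariant vector, so $u_\lambda(v,\cdot)\ne0$.

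If $(u'_\lambda)$ is another multiplicative family, write $u'_\lambda(v,w)=u_\lambda(\gamma_\lambda^{-1}v,w)$. Then \eqref{eq:product} gives $\gamma_\lambda\otimes\gamma_\mu=\bigoplus_\nu1\otimes\gamma_\nu$. By Tannaka duality, all the $\gamma_\lambda$ come from a single element of $\LG$.

Apply this to $u'_\lambda(v,w)=u_\lambda(v,\gamma w)$ for $\gamma\in\LG$. We obtain an antiholomorphic automorphism $\vartheta$ of $\LG$ such that
$$u_\lambda(\vartheta(\gamma)v,\gamma w)=u_\lambda(v,w).$$
Both $\vartheta$ and $\gamma\mapsto\tau(\bar\gamma)$ carry each irreducible representation to its conjugate dual, so they differ by an inner automorphism. Translating the first argument, we may therefore fix one multiplicative family $(u_\lambda)$ for which $\vartheta(\gamma)=\tau(\bar\gamma)$.

For any $\chi$ and $e$ as above, it follows that
\begin{equation}\label{eq:he}
h^e_\lambda(v,w)=u_\lambda(\gamma^{-1}v,w)
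\end{equation}
with some $\gamma\in\LG$. Being horizontal, $h^e_\lambda$ is invariant under the pair of monodromies $(\rho,\tau\circ\rho)$. The form $u_\lambda$ is invariant under $(\bar\rho,\tau\circ\rho)$. Hence $\gamma\bar\rho\gamma^{-1}=\rho$, and $\chi$ is real.

\subsubsection{Existence}
Conversely, let $\chi$ be real. Under the Riemann--Hilbert correspondence, Hermitian duality is Verdier duality followed by complex conjugation. Verdier duality changes the eigenvalue of a Hecke eigensheaf by $\tau$. Complex conjugation conjugates it, since the geometric Satake equivalence is defined over $\mathbb R$. Thus $\Delta_{\chi^*}^h$ is a Hecke eigensheaf whose eigenvalue has monodromy $\bar\rho$, which is conjugate to $\rho$. By Theorem \ref{thm:sheaves}(2), both $\Delta_\chi$ and $\Delta_{\chi^*}^h$ are direct sums of shifts of one object. Both are irreducible on each component, so they are isomorphic. Now \eqref{eq:hom} gives $\cD(\chi,\chi^*)\ne0$. \qed

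\subsection{Proof of Theorem \ref{thm:main}}
Put $E_\chi=\iota^{-1}\cD(\chi,\chi^*)$. In view of Theorem \ref{thm:distr} and \eqref{eq:hom}, it remains to show that these spaces are orthogonal and span $\cH$.

By Theorem \ref{thm:reg} and \eqref{eq:formal}, the $H_\lambda(x)$ with $\lambda\ne0$ are commuting compact normal operators. By Theorem \ref{thm:kernel}, they have no common kernel, even for a fixed $\lambda$. So $\cH$ is the Hilbert sum of their joint eigenspaces, which are finite-dimensional and contained in $\cS$. Let $\cH_0$ be the algebraic sum. It is stable under complex conjugation.

The algebras $A$ and $\bar A$ commute with the Hecke operators on $\cD$. By Theorem \ref{thm:reg}, they therefore preserve the image under $\iota$ of each joint eigenspace. By Corollary \ref{cor:parts}, the adjoint of $D$ on $\cH_0$ is $\overline{D^t}$, which commutes with $D$. So $A$ and $\bar A$ act on $\cH_0$ by commuting, locally finite, normal operators. Hence $\cH_0$ is the orthogonal sum of their joint eigenspaces. By Theorem \ref{thm:distr}, these are the spaces $E_\chi$ with $\chi$ real. \qed

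\subsection{Proof of Theorem \ref{thm:hecke}}
Formula \eqref{eq:eigenvalue} follows from \eqref{eq:he} and Proposition \ref{prop:h}(3). Only the simplicity of the spectrum remains. The vectors $e_z$ have distinct eigenvalues, so we must show that the functions $\beta_\lambda$ determine $\chi$.

On a coordinate disc, $\beta_\lambda$ is the restriction to the diagonal of
$$\beta_\lambda(x,y)=h^e_\lambda\big(s_{\lambda,\chi}(x),s_{\lambda,\chi^*}(y)\big).$$
This function is holomorphic in $x$ and antiholomorphic in $y$, so it is determined by $\beta_\lambda$. Fix $y$. By \eqref{eq:he}, the horizontal covectors $\ell_\lambda=h^e_\lambda(\cdot,s_{\lambda,\chi^*}(y))$ are highest weight vectors for a single horizontal Borel subalgebra. By the proof of Lemma \ref{lem:generate}, it is opposite to the oper Borel subalgebra on a smaller disc.

In a frame adapted to the two subalgebras, the oper takes the Miura form $\partial_x+p_{-1}+m(x)$. Here $p_{-1}$ is the sum of the negative simple root vectors, $m$ takes values in the Cartan subalgebra, and $s_\lambda$ is constant. The covector $\ell_\lambda$ kills all lower weight spaces, so
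$$\lambda(m(x))=\partial_x\log\ell_\lambda(s_\lambda)=\partial_x\log\beta_\lambda(x,y).$$
Thus the eigenvalues determine $\chi$ on a disc, and hence on $X$. \qed

\appendix

\section{Opers and Hecke eigensheaves: known results}

\subsection{Schubert varieties}\label{sub:schubert}
Let $\Gr_\mu$ be the $G[[t]]$-orbit of $t^\mu$ in the affine Grassmannian, with closure $\oGr_\mu$. A point of the affine Grassmannian defines a lattice $\Lambda\subset\fg((t))$. Let $\cL$ be the line bundle with fibres
$$\det(\Lambda/t^n\fg[[t]])\otimes\det(\fg[[t]]/t^n\fg[[t]])^{-1},\qquad n\gg0.$$
Its inverse is the Pl\"ucker bundle, and is ample on $\oGr_\mu$. The tangent space to $\Gr_\mu$ is $\fg[[t]]/(\fg[[t]]\cap\Lambda)$, and the residue pairing identifies its dual with $\Lambda/(\fg[[t]]\cap\Lambda)$. So $\cL$ restricts to $\omega_{\Gr_\mu}^{\otimes2}$.

Let $W_\mu\to\oGr_\mu$ be an equivariant resolution, obtained by blowing up invariant centres over the boundary. Then $\cL^{-a}(-E)$ is ample on $W_\mu$ for some $a>0$ and some effective invariant divisor $E$ disjoint from $\Gr_\mu$. The variety $\oGr_\mu$ is normal and Gorenstein with rational singularities, and its boundary has codimension at least two; see \cite{BK1} and \cite[\S5.2]{BK2}. Hence the isomorphism above extends to an equivariant morphism
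\begin{equation}\label{eq:canonical}
\cL\to\omega_{W_\mu}^{\otimes2}.
\end{equation}

\subsection{Opers}\label{sub:opers}
An oper is a flat $\LG$-bundle with a Borel reduction whose derivative lies in the span of the negative simple root spaces, and has a nowhere vanishing component along each of them. The theta characteristic singles out a component $\Op$ of the space of opers. By \cite{BD} (see \cite[Theorem 1.6]{EFK2}), $A=\mathcal O(\Op)$ is the algebra of global differential operators on $\omega^{1/2}$ over each component of $\cB$. Transposition preserves this algebra, and by \cite[\S\S3.4, 4]{EFK1},
\begin{equation}\label{eq:transpose}
D^t(\chi)=D(\chi^*).
\end{equation}
The universal oper and $V_\lambda$ give a vector bundle $\cV_\lambda$ on $\Op\times X$. Its highest weight line is $\omega_X^{d/2}$, where $d=\dim\Gr_\lambda$. A local coordinate gives a generator $s_\lambda$ of this line, up to a sign that cancels in sesquilinear expressions.

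\subsection{The universal eigenmodule}\label{sub:BD}
Let $M$ be the right $D$-module on $\cB$ induced from $\omega^{1/2}$. The algebra $A$ acts on it by endomorphisms. Let $\IC_\lambda$ be the simple $D$-module on the affine Grassmannian that corresponds to $V_\lambda$. The Hecke functor $\sT_{\lambda,x}$ takes the twisted external product with $\IC_\lambda$ on the closure of $Z_\lambda$, followed by direct image under $q$. For variable $x$ we write $\sT_\lambda$. We label these functors as in \cite{EFK2}, so that $\sT_{\lambda,x}$ and $H_\lambda(x)$ use the same correspondence. The form $a_\lambda$ defines a morphism $M\to\sT_{\lambda,x}M$.

\begin{thm}[{\cite[\S\S5.2, 5.4, 8.1]{BD}}]\label{thm:BD}
\hfill
\begin{enumerate}
\item The complex $\sT_\lambda M$ is concentrated in degree zero. There are $A$-linear isomorphisms $\sT_\lambda M\simeq M\boxtimes_A\cV_\lambda$ of $D$-modules on $\cB\times X$, compatible with tensor products and with interchanging modifications at distinct points.
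\item The morphism defined by $a_\lambda$ is a nonzero constant multiple of $1\otimes s_\lambda(x)$.
\end{enumerate}
\end{thm}

Part (2) reflects the local origin of (1). The $G[[t]]$-invariant critically twisted sections of $\IC_\lambda$ form the module $\cV_\lambda$ over opers on the formal disc, equivariantly for loop rotation. The lowest weight space of that module is spanned by $s_\lambda$, and the invariant twisted volume form on $\Gr_\lambda$ has this weight.

\subsection{Eigensheaves}\label{sub:eigensheaves}
For $\chi\in\Op$, the module $\Delta_\chi=M\otimes_A\C_\chi$ is a holonomic Hecke eigensheaf. Its eigenvalue is the local system underlying $\chi$, which is irreducible \cite{BD}.

\begin{thm}\label{thm:sheaves}
\hfill
\begin{enumerate}
\item The module $\Delta_\chi$ has regular singularities, and is irreducible on each component of $\cB$ \textup{(\cite{AGKRRV}, \cite{FR}; see \cite[Theorem 1.12]{EFK2})}.
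\item The derived category of Hecke eigensheaves with a given irreducible eigenvalue is equivalent to that of vector spaces \textup{(\cite{GR})}.
\end{enumerate}
\end{thm}

\section{Integrability and distribution-valued pairings}

\subsection{Transfer of integrability}
Let $p:\bar I\to V$ be a proper morphism of smooth complex varieties. Let $\partial\subset\bar I$ be a divisor with simple normal crossings, with complement $I$. Suppose we are given a line bundle $\cM$ on $V$ and an isomorphism $p^*\cM\simeq\omega_I$.

Choose a model of these data over a finitely generated subring of $\C$. Enlarge the subring so that the components of $\partial$ stay geometrically irreducible with normal crossings in every fibre, and so that the orders of the isomorphism along them do not change. Fix a maximal ideal, and let $k$ run over the finite extensions of its residue field. Local generators of $\cM$ define a measure on $\bar I(k[[t]])\cap I(k((t)))$. Let $\cT_k$ be the set of arcs meeting $\partial$ with multiplicity one.

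\begin{thm}\label{thm:transfer}
If $\vol(\cT_k)\to0$ as $q=|k|\to\infty$, then the isomorphism extends to a morphism $p^*\cM\to\omega_{\bar I}$. In particular, continuous compactly supported sections of $|\cM|$ on $V(\C)$ pull back to integrable densities on $I(\C)$.
\end{thm}

\begin{proof}
Let $E$ be a component of $\partial$, of dimension $d-1$, and let $m$ be the order of the isomorphism along $E$. By Lang--Weil, $(1+o(1))q^{d-1}$ points of $E(k)$ lie on no other component. The arcs through such a point that are transversal to $E$ have volume $(1-q^{-1})q^{-d-m}$. So $\vol(\cT_k)\ge(1+o(1))q^{-1-m}$, which forces $m\ge0$. The last assertion follows because $p$ is proper.
\end{proof}

\subsection{Absence of boundary terms}

\begin{lem}\label{lem:pv}
Let $p:W\to V$ be a proper morphism of smooth complex varieties. Let $\eta_i,\eta'$ be holomorphic top forms on $W$, and let $D_i$ be finitely many holomorphic differential operators on $V$. Suppose that the distribution
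$$u(\varphi)=\sum_i\int_Wp^*(D_i\varphi)\,\eta_i\wedge\bar\eta'$$
vanishes on a Zariski open subset of $V$ whose preimage is dense in $W$. Then $u=0$.
\end{lem}

\begin{proof}
We may assume $V$ affine. Choose a regular function $F$ which vanishes on the support of $u$, but not identically on any component of $W$. For a test function $\varphi$ and $\operatorname{Re}s\gg0$, we have $u(|F|^{2s}\varphi)=0$, where $|F|$ is now the usual absolute value. Since $D_i$ is holomorphic,
$$D_i(|F|^{2s}\varphi)=|F|^{2s}D_i\varphi+s\sum_jF^{-j}|F|^{2s}\varphi_{ij}(s),$$
where the $\varphi_{ij}(s)$ are test functions depending polynomially on $s$.

The integral of $F^{-j}|F|^{2s}$ against a smooth compactly supported top form on $W$ continues holomorphically to a half-plane $\operatorname{Re}s>-\delta$ with $\delta>0$. This is the usual construction of principal values. After a resolution $F$ is locally a monomial, and integration over the angular variables removes every term of the Taylor expansion that fails to cancel $F^{-j}$. Continuing our identity to $s=0$, we get $u(\varphi)=0$.
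\end{proof}

\subsection{Pairings}\label{sub:pairings}
A \emph{pairing} between right $D$-modules $N,N'$ on a smooth variety is a map from $N\otimes_\C\overline{N'}$ to currents of top degree, linear over the holomorphic and the antiholomorphic differential operators. We use the following facts, for which see \cite{Ka}, \cite[Chapter 1]{Sa} and \cite[Chapter 12]{Mo}. Universal nonzero normalizing constants play no role.

\begin{itemize}
\item[(P1)] Pairings have external products and smooth pullbacks, and are compatible with Kashiwara's equivalence for closed embeddings. They are therefore defined on singular varieties and, by descent, on stacks.
\item[(P2)] For a projective morphism $p$, a pairing between coherent algebraic $D$-modules $N,N'$ induces a pairing between $H^0p_+N$ and $H^0p_+N'$. On the images of sections of $N$ and $N'$, it is the direct image of currents. The construction is functorial and commutes with smooth base change and external products. It is compatible with composition of morphisms, which we use only when the intermediate direct images lie in degree zero.
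\item[(P3)] On regular holonomic modules there is an exact duality $N\mapsto N^h$, called the Hermitian dual. Pairings between $N$ and $N'$ are the same as morphisms $N\to N'^h$. Under the Riemann--Hilbert correspondence, this duality is the complex conjugate of Verdier duality. A pairing is called nondegenerate if the morphism is an isomorphism, and projective direct images preserve nondegeneracy.
\end{itemize}

Regular top forms on $W_\lambda$ give local sections of $\IC_\lambda$, because $\IC_\lambda$ is a summand of the direct image of $\omega_{W_\lambda}$.

\begin{lem}\label{lem:IC}
There is a nondegenerate $G[[t]]$-invariant pairing $\sS_\lambda$ on $\IC_\lambda$ whose value on two such forms $\eta,\eta'$ is the direct image of $\eta\wedge\bar\eta'$.
\end{lem}

\begin{proof}
Embed $\oGr_\lambda$ equivariantly in a smooth variety, and let $p$ be the map from $W_\lambda$ to it. Since $\IC_\lambda$ is simple, it is generated by the forms in question. Put
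$$\sS_\lambda(\eta D,\eta'D')=p_*(\eta\wedge\bar\eta')D\bar D'.$$
A relation $\sum\eta_iD_i=0$ gives a current that vanishes away from the boundary of $\oGr_\lambda$, and hence vanishes by Lemma \ref{lem:pv}. The same holds in the second argument, by conjugation. So $\sS_\lambda$ is well defined, and it is invariant by construction. It is a nonzero pairing on a simple module, so it is nondegenerate by (P3).
\end{proof}

\end{document}
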